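\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}

\title[Real Schubert calculus beyond the Grassmannian]{Lagrangian subspaces, Levi-movability, and real Schubert calculus}
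\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Schubert problem is called \emph{fully real} if, for some choice of real reference flags, its complex solutions are distinct and all real. Vakil (2006) proved that every Schubert problem on a Grassmannian is fully real. We prove the same for the Lagrangian Grassmannian, where the flags of the Shapiro--Shapiro conjecture can give no real solutions at all. We also prove that every Levi-movable Schubert problem, in the sense of Belkale and Kumar (2006), is fully real on every flag variety of type $A$, $D$, or $E$. One explicit tuple of flags serves for all of these problems at once. It follows that the Schubert calculus of every cominuscule flag variety is fully real. The proofs use neither a Littlewood--Richardson rule nor the Bethe ansatz. We show instead that the solutions form an unramified cover of $\Spec\Z((t))$, so that their reality comes from Minkowski's theorem that $\Q$ has no nontrivial unramified extension.
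\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

\noindent Let $G$ be a split, simply connected, semisimple group, with a Borel subgroup $B$ and a parabolic subgroup $P\supseteq B$. We call the points of $G/B$ \emph{flags}. A flag $F$ divides $G/P$ into Schubert cells $X_w^\circ(F)$, whose closures $X_w(F)$ are the Schubert varieties. A \emph{Schubert problem} on $G/P$ is a list $(w_1,\dots,w_r)$ for which the codimensions of the $X_{w_i}$ add up to $\dim G/P$. Given flags $F_1,\dots,F_r$, its \emph{solutions} are the points of
\begin{equation}\label{schubert_problem}
X_{w_1}(F_1)\cap\cdots\cap X_{w_r}(F_r).
\end{equation}
We call \eqref{schubert_problem} \emph{transverse} if every solution lies in all of the cells $X^\circ_{w_i}(F_i)$, and their tangent spaces there intersect in zero. This holds for general complex flags \cite{Kle74}, and the number of solutions is then an intersection number in $H^*(G/P)$. The problem is \emph{fully real} if there are real flags for which \eqref{schubert_problem} is transverse and consists of real points.

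Fulton \cite[Section 7.2]{Ful84} asked how many solutions of an enumerative problem can be real. Whether Schubert problems are fully real has been a guiding case of this question; see the surveys \cite{Sot03,Sot10}. For Grassmannians there are two proofs that they are. Vakil \cite{Vak06a,Vak06b} deduced it from his geometric Littlewood--Richardson rule. Mukhin, Tarasov, and Varchenko \cite{MTV09a,MTV09b} proved the Shapiro--Shapiro conjecture, which says that one may use flags osculating a real rational normal curve. Karp \cite{Kar24} conjectured that the solutions are then totally positive when the points of osculation are positive, and Karp and Purbhoo \cite{KP23} proved this.

Both approaches extend to a few other spaces. Coskun \cite{Cos09} gave a geometric rule for two-step flag varieties, and Purbhoo \cite{Pur10} proved the Shapiro--Shapiro conjecture for maximal orthogonal Grassmannians. However, no geometric rule is known for a general $G/P$, and the Shapiro--Shapiro conjecture is false both for flag varieties of type $A$ \cite{RSSS06} and for the Lagrangian Grassmannian \cite{Sot00}.

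In this paper we give a third approach, which is arithmetic, and use it to prove two theorems on full reality.

\subsection*{The Lagrangian Grassmannian}
Let $\LG_n$ be the variety of Lagrangian subspaces of a symplectic vector space of dimension $2n$. Sottile \cite{Sot00} showed that if $n\ge2$ and all the conditions have codimension one, then real osculating flags give \emph{no} real solutions. To our knowledge, it has remained open whether other flags can make all solutions of a Schubert problem on $\LG_n$ real. Our first main result is that they can.

\begin{thm}\label{thm_lagrangian}
Let $n\ge1$ and $r\ge3$. There exist real isotropic flags $F_1,\dots,F_r$ such that for every Schubert problem $(w_1,\dots,w_r)$ on $\LG_n$, the intersection \eqref{schubert_problem} is transverse and all of its points are real.
\end{thm}

\begin{eg}\label{eg_intro}
Let $n:=2$, and consider the Lagrangian planes which meet three given, pairwise transverse, Lagrangian planes. We may write the ambient space as $E\oplus E$ with $E=\C^2$, so that the given planes are the two summands and the diagonal. The symplectic form then comes from a symmetric bilinear form $Q$ on $E$. The two solutions are the planes $A\oplus A$, where $A$ is an isotropic line of $Q$. They are real precisely when $Q$ is indefinite. Osculating flags make $Q$ definite.
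\end{eg}

In general we take $Q$ to be diagonal, with entries of alternating sign and rapidly decreasing size.

\subsection*{Levi-movable problems}
Belkale and Kumar \cite{BK06} singled out a class of Schubert problems on an arbitrary $G/P$, called \emph{Levi-movable}; we recall the definition in Section \ref{sec_levi}. Their intersection numbers are the structure constants of the Belkale--Kumar product on $H^*(G/P)$. They play the part in the Horn problem for $G$ that Grassmannian Schubert problems play for $\SL_n$. Our second main result extends Vakil's theorem to this class. Recall that $G$ is \emph{simply laced} if its simple factors have type $A$, $D$, or $E$.

\begin{thm}\label{thm_levi}
Let $G$ be simply laced, let $r\ge3$, and let $F_1(t),\dots,F_r(t)$ be the flags of Definition \ref{defn_flags}. Then for all sufficiently small $t>0$, every parabolic subgroup $P$, and every Levi-movable Schubert problem $(w_1,\dots,w_r)$ on $G/P$, the intersection
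\[
X_{w_1}(F_1(t))\cap\cdots\cap X_{w_r}(F_r(t))
\]
is transverse and all of its points are real. Moreover, these points are given by convergent Laurent series in $t$ with rational coefficients.
\end{thm}

The variety $G/P$ is \emph{cominuscule} if $G$ is simple and the unipotent radical of $P$ is abelian and nontrivial. These varieties are the irreducible compact Hermitian symmetric spaces. On them, every Schubert problem with nonzero intersection number is Levi-movable. Combining the two theorems gives the following.

\begin{cor}\label{cor_cominuscule}
Every Schubert problem on a cominuscule flag variety is fully real.
\end{cor}

We do not settle full reality for all $G/P$. Our arguments do not reach problems which are not Levi-movable, nor the remaining flag varieties of groups which are not simply laced.

Here is the idea of the proof of Theorem \ref{thm_levi}. Regard $F_1,\dots,F_r$ as the vertices of a closed polygon. We show that a failure of transversality allows one to bend this polygon at its vertices, by unipotent elements depending polynomially on a parameter, while keeping it closed. A valuation argument shows that the polygon $F_1(t),\dots,F_r(t)$ cannot be bent. Both steps work over every residue field of $\Z((t))$. Hence the solutions form an unramified cover of $\Spec\Z((t))$, and such a cover splits.

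This argument cannot apply to $\LG_n$ as it stands, since the problem in Example \ref{eg_intro} is inseparable in characteristic $2$. To prove Theorem \ref{thm_lagrangian} we first let $Q$ degenerate. The solutions then collide in groups whose size is a power of $2$, and the limit is an incidence problem of type $A$. We apply the arithmetic argument to the limit. The alternating signs of $Q$ ensure that each group separates into real solutions.

Several ingredients have precedents. Our flags approach one another along a reduced word, as in Vakil's degeneration \cite{Vak06a}, although we never identify the intermediate varieties. The leading term in Lemma \ref{leading_term} appears, for reduced words, in work of Knutson \cite{Knu09}. Lemma \ref{rigidity} is an elementary instance of the principle that affine lines in a log Calabi--Yau variety miss the general points of its skeleton; cf.\ \cite{KY23}. The word ``bending'' is borrowed from hyperbolic geometry. For other recent reality statements about incidence problems, see \cite{HMPS26}.

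\subsection*{Outline}
Section \ref{sec_background} sets up notation, gives the arithmetic criterion for reality, and constructs the flags. Theorem \ref{thm_levi} is proved in Section \ref{sec_levi_proof}. Theorem \ref{thm_lagrangian} and Corollary \ref{cor_cominuscule} are proved in Section \ref{sec_lagrangian}.

\section{Flag varieties and Laurent series}\label{sec_background}

\noindent This section contains the tools common to both theorems. For groups and flag varieties over $\Z$, we refer to \cite[Part II]{Jan03}.

\subsection{Notation}
We write $[n]:=\{1,\dots,n\}$. We regard $G$ as a Chevalley group scheme over $\Z$. Let $B^-$ be the Borel subgroup opposite to $B$, and let $U$ be the unipotent radical of $B$. Let $w_0$ be the longest element of the Weyl group. For a root $\alpha$, let $x_\alpha$ be the root subgroup and $e_\alpha$ the root vector. For each simple root we have a homomorphism $\varphi_i:\SL_2\to G$.

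For a flag $F=gB$, set $U(F):=gUg^{-1}$ and $X_w^\circ(F):=gBwP/P$. Here $w$ runs over the minimal coset representatives. The cells are affine spaces over $\Z$, and the union $X_w(F)$ of the cells $X^\circ_{w'}(F)$ with $w'\le w$ in the Bruhat order is closed. The flags $gB$ and $g'B$ are \emph{opposite} if $g^{-1}g'\in Bw_0B$. The group $U(F)$ acts freely on the flags opposite to $F$.

\subsection{Levi-movability}\label{sec_levi}
Let $L$ be the standard Levi subgroup of $P$. Let $U_P$ be the unipotent radical of $P$, with Lie algebra $\fu$ and set of roots $\Phi_P$. Put
\[
\Phi(w):=\{\alpha\in\Phi_P : w\alpha>0\}.
\]
The cell $X_w^\circ(w^{-1}B)$ passes through the base point of $G/P$. Its tangent space there is spanned by the $e_{-\alpha}$ with $\alpha\in\Phi_P\setminus\Phi(w)$. In particular $\codim X_w=|\Phi(w)|$.

\begin{defn}[Belkale and Kumar \cite{BK06}]
A Schubert problem $(w_1,\dots,w_r)$ is \emph{Levi-movable} if, for general $l_1,\dots,l_r\in L(\C)$, the cells $X^\circ_{w_i}(l_iw_i^{-1}B)$ meet transversely at the base point.
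\end{defn}

The \emph{level} of $\alpha\in\Phi_P$ is the sum of its coefficients on the simple roots which are not roots of $L$. Let $c_j$ be the number of roots of level $j$ in $\Phi_P$, and let $c_j(w)$ be the number in $\Phi(w)$. The roots of level at least $j$ define a normal subgroup $U_{\ge j}$ of $P$, with Lie algebra $\fu_{\ge j}$.

\begin{lem}\label{levels}
Let $(w_1,\dots,w_r)$ be Levi-movable, and let $w_i'\le w_i$ for all $i$. Then
\[
\sum_{i=1}^r\sum_{l\ge j}c_l(w_i')\ \ge\ \sum_{l\ge j}c_l\qquad\text{for all }j\ge1.
\]
\end{lem}

\begin{proof}
The group $L$ preserves the grading of the tangent space by level. So transversality holds in each level separately, and hence $\sum_i c_l(w_i)=c_l$ for all $l$. Next, for $gP\in X_w^\circ(B)$, the number $\sum_{l\ge j}c_l(w)$ is the dimension of $\operatorname{Lie}(U)\cap\Ad(g)\fu_{\ge j}$. This dimension is upper semicontinuous in $gP$, so it cannot decrease when $w$ decreases.
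\end{proof}

\subsection{A criterion for reality}
Let $\Lambda:=\Z((t))=\Z[[t]][t^{-1}]$. The ring $\Z[[t]]$ is a regular domain of dimension $2$, and $t$ lies in all of its maximal ideals. Therefore $\Lambda$ is a Dedekind domain. By a \emph{$\Lambda$-field} we mean an algebraically closed field $K$, of any characteristic, with a ring homomorphism $\Lambda\to K$.

\begin{lem}\label{valuation}
Every $\Lambda$-field has a valuation ring whose maximal ideal contains $t$.
\end{lem}

\begin{proof}
For every $f\in\Z[[t]]$, the element $1-tf$ is a unit. Hence $t$ is not invertible in the image of $\Z[[t]]$ in $K$. Now apply Chevalley's extension theorem to a maximal ideal of this image which contains $t$.
\end{proof}

We use the following case of Abhyankar's lemma. Its tameness hypothesis holds automatically here, since the generic point of the divisor $t=0$ has characteristic zero.

\begin{thm}[{\cite[Expos\'e XIII, 5.2 and 5.3]{SGA1}}]\label{abhyankar}
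Let $p$ be a prime, and let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. Every finite \'etale algebra over $W((t))=W[[t]][t^{-1}]$ is a product of algebras $W((t^{1/e}))$ with $p\nmid e$.
\end{thm}

The next statement is a form of the known fact that $\Spec\Lambda$ is simply connected. We include the proof.

\begin{prop}\label{criterion}
Let $Y$ be a projective scheme over $\Z$, and let $S$ be a closed subset of $Y\times\Spec\Z[t^{\pm1}]$. Let $\mathcal S$ be its preimage in $Y\times\Spec\Lambda$, with the reduced scheme structure. Suppose that for every $\Lambda$-field $K$, all tangent spaces of the fiber $\mathcal S_K$ are zero. Then for all sufficiently small real $t>0$, the set $S_t(\C)$ is finite and consists of real points. These points are given by convergent Laurent series in $t$ with rational coefficients.
\end{prop}

\begin{proof}
The scheme $\mathcal S$ is proper and unramified over $\Lambda$, and hence finite. Let $A$ be its coordinate ring modulo $\Lambda$-torsion. Then $A$ is flat and unramified, so it is a finite \'etale $\Lambda$-algebra.

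Consider one of the fields into which $A\otimes_\Lambda\Q((t))$ decomposes. It has the form $E((\pi))$, where $E$ is a number field and $\pi^e\in E^\times t$ for some $e\ge1$. Fix a prime $p$, and let $M:=W[1/p]$. Extending scalars to $M((t))$, we see that $(E\otimes_\Q M)((\pi))$ is a direct factor of $A\otimes_\Lambda M((t))$. By Theorem \ref{abhyankar}, the latter is a product of fields $M((t^{1/e'}))$ with $p\nmid e'$. Comparing ramification indices gives $p\nmid e$. Comparing residue fields shows that $E\otimes_\Q M$ is a product of copies of $M$, so $p$ is unramified in $E$. Since $p$ was arbitrary, we get $e=1$, and $E=\Q$ by Minkowski's theorem.

Thus every geometric point of the fiber of $S$ over $\Q(t)$ is defined over $\Q((t))$. Its coordinates are algebraic over $\Q(t)$, so they converge for small $t\ne0$. Distinct points have distinct values at small $t$. These values exhaust $S_t(\C)$, because all but finitely many complex fibers have as many points as the geometric generic fiber.
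\end{proof}

\subsection{Bending}
Fix $r\ge3$, and let $m$ be the length of $w_0$. Let $(i_1,\dots,i_N)$ be a concatenation of $r-2$ reduced words for $w_0$, so that $N=(r-2)m$. For $a=(a_1,\dots,a_N)$ and $0\le k\le N$, put
\[
g_k(a):=\varphi_{i_1}\begin{pmatrix}a_1&-1\\1&0\end{pmatrix}\cdots\varphi_{i_k}\begin{pmatrix}a_k&-1\\1&0\end{pmatrix}.
\]
Define flags
\begin{equation}\label{chain}
F_j:=g_{(j-1)m}(a)B\quad\text{for }1\le j\le r-1,\qquad F_r:=w_0B.
\end{equation}
For one reduced word, the $a_k$ are the usual Bott--Samelson coordinates on $Bw_0B/B$. Applying this $r-2$ times, we see that \eqref{chain} identifies $\mathbb A^N$ with the variety of sequences $(F_1,\dots,F_{r-1})$ such that $F_1=B$ and each flag is opposite to the preceding one.

Let $v_i$ be a highest weight vector of the $i$th fundamental Weyl module, and let $\Delta_i(g)$ be the coefficient of $v_i$ in $gv_i$. Then $g\in B^-B$ if and only if all $\Delta_i(g)$ are nonzero. So $F_{r-1}$ is opposite to $F_r$ if and only if
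\[
\Delta(a):=\prod_i\Delta_i(g_N(a))\ \in\ \Z[a_1,\dots,a_N]
\]
is nonzero.

\begin{lem}\label{leading_term}
In the lexicographic order with $a_N>\cdots>a_1$, the leading term of $\Delta$ is $a_1\cdots a_N$.
\end{lem}

\begin{proof}
The last factor of $g_k(a)$ fixes $v_i$ if $i\ne i_k$. If $i=i_k$, it sends $v_i$ to $a_kv_i$ plus a constant vector. By induction on $k$, the leading term of $\Delta_i(g_k(a))$ is the product of those $a_l$ with $l\le k$ and $i_l=i$.
\end{proof}

\begin{defn}\label{defn_flags}
Choose positive integers $d_1,\dots,d_N$ such that, when $a_k$ is given degree $d_k$, the monomial $a_1\cdots a_N$ has larger degree than every other monomial of $\Delta$. By Lemma \ref{leading_term}, any sequence which increases fast enough will do. Let $F_1(t),\dots,F_r(t)$ be the flags \eqref{chain} with $a_k=t^{-d_k}$. They are defined over $\Z[t^{\pm1}]$.
\end{defn}

\begin{defn}
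Let $F_1,\dots,F_r$ be flags over a field $K$. A \emph{bending} is a tuple of morphisms $u_j:\mathbb A^1_K\to U(F_j)$ such that
\[
u_j(0)=1\ \text{ for all }j,\qquad u_1(z)u_2(z)\cdots u_r(z)=1.
\]
It is \emph{trivial} if every $u_j$ is constant.
\end{defn}

\begin{lem}\label{rigidity}
Over a $\Lambda$-field $K$, every bending of $F_1(t),\dots,F_r(t)$ is trivial.
\end{lem}

\begin{proof}
Write $F_j:=F_j(t)$ and $d:=d_1+\cdots+d_N$. The element $t^d\Delta(t^{-d_1},\dots,t^{-d_N})$ lies in $1+t\Z[t]$, so it is a unit of $\Lambda$. Therefore $F_j$ is opposite to $F_{j+1}$ for all $1\le j\le r-1$.

Given a bending, define
\[
\widetilde F_j(z):=u_1(z)\cdots u_{j-1}(z)F_j=u_1(z)\cdots u_j(z)F_j.
\]
Then $\widetilde F_1(z)=F_1$ and $\widetilde F_r(z)=F_r$. The pair $(\widetilde F_j(z),\widetilde F_{j+1}(z))$ is a translate of $(F_j,F_{j+1})$, so it consists of opposite flags. Hence the $\widetilde F_j(z)$ are given by \eqref{chain} for some polynomials $a_k(z)\in K[z]$. Moreover $\Delta(a(z))$ has no zeros in $K$, so it is constant.

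Write $a_k(z)=t^{-d_k}p_k(z)$. Since $p_k(0)=1$, each $p_k$ is a product of factors $1-cz$ with $c\ne0$. Suppose that at least one such factor occurs. Let $\mathcal O$ be a valuation ring as in Lemma \ref{valuation}, and let $c_0$ have least valuation among all the $c$ which occur. Replace $z$ by $z/c_0$. Now every $p_k$ lies in $\mathcal O[z]$, and at least one of their reductions $\bar p_k$ is nonconstant. By the choice of the $d_k$, the polynomial $t^d\Delta(a(z))\in\mathcal O[z]$ reduces to $\bar p_1\cdots\bar p_N$. This is nonconstant, a contradiction.

So $\widetilde F_j(z)=F_j$ for all $j$. Then $u_1(z)\in U(F_1)$ fixes the opposite flag $F_2$, which forces $u_1(z)=1$. In the same way $u_2(z)=\cdots=u_{r-1}(z)=1$, and finally $u_r(z)=1$.
\end{proof}

\section{Proof of Theorem \ref{thm_levi}}\label{sec_levi_proof}

\noindent In this section $G$ is simply laced. This hypothesis enters through two facts, both valid in every characteristic.

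First, the Lie algebra $\mathfrak g$ has an invariant bilinear form over $\Z$ with $(e_\alpha,e_{-\alpha})=\pm1$ for all roots $\alpha$. It identifies $\fu$ with the cotangent space of $G/P$ at the base point, equivariantly for $P$.

Second, let $\gr_j\fu:=\fu_{\ge j}/\fu_{\ge j+1}$. The map $\prod x_\alpha(b_\alpha)\mapsto\sum b_\alpha e_\alpha$ gives an isomorphism
\begin{equation}\label{graded}
U_{\ge j}/U_{\ge j+1}\ \cong\ \gr_j\fu.
\end{equation}
It is $P$-equivariant. Indeed, let $\beta$ be a root of $P$. If $\alpha+\beta$ is a root, then conjugation by $x_\beta(c)$ sends $x_\alpha(b)$ to $x_\alpha(b)x_{\alpha+\beta}(\pm bc)$ and sends $e_\alpha$ to $e_\alpha\pm ce_{\alpha+\beta}$, with the same sign. Otherwise it fixes both. Note also that $U_{\ge j}/U_{\ge j+1}$ is central in $U_P/U_{\ge j+1}$.

\begin{prop}\label{transverse}
Let $F_1,\dots,F_r$ be flags over an algebraically closed field $K$ which have no nontrivial bending. Then \eqref{schubert_problem} is transverse for every Levi-movable Schubert problem.
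\end{prop}

\begin{proof}
Take a solution. After translating all the flags by an element of $G(K)$, we may assume that it is the base point. Then $F_i=p_iw_i'^{-1}B$ for some $p_i\in P(K)$ and $w_i'\le w_i$. Put
\[
H_i:=p_i\Big(\prod_{\alpha\in\Phi(w_i')}x_\alpha(K)\Big)p_i^{-1}\ \subseteq\ U_P\cap U(F_i).
\]
Its Lie algebra $\fh_i\subseteq\fu$ is the conormal space of $X^\circ_{w_i'}(F_i)$ at the base point. Give $\fh_i$ the filtration induced from $\fu$. The subspace $\gr_j\fh_i\subseteq\gr_j\fu$ has dimension $c_j(w_i')$, and it is the image of $H_i\cap U_{\ge j}$ under \eqref{graded}. Using the root subgroups, we can lift any polynomial map $\mathbb A^1\to\gr_j\fh_i$ which vanishes at $0$ to a morphism $\mathbb A^1\to H_i\cap U_{\ge j}$ which sends $0$ to $1$.

We claim that all of the summation maps
\[
\sigma_j:\bigoplus_{i=1}^r\gr_j\fh_i\to\gr_j\fu
\]
are injective. Suppose not, and let $j$ be the largest index for which $\sigma_j$ has a nonzero kernel. The maps $\sigma_l$ with $l>j$ are injective. By Lemma \ref{levels}, the total dimension of their sources is at least that of their targets. Hence they are all bijective.

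Take a nonzero $(\xi_1,\dots,\xi_r)\in\ker\sigma_j$, and lift each $z\xi_i$ to $u_i(z)\in H_i\cap U_{\ge j}$. The product $u_1(z)\cdots u_r(z)$ lies in $U_{\ge j+1}$. Suppose more generally that it lies in $U_{\ge l}$ for some $l>j$, and let $\eta(z)$ be its image in $\gr_l\fu$. Write $-\eta(z)=\sum_i\eta_i(z)$ with $\eta_i(z)\in\gr_l\fh_i$, using $\sigma_l^{-1}$. Multiply each $u_i(z)$ by a lift of $\eta_i(z)$. By centrality, the new product lies in $U_{\ge l+1}$. After finitely many such corrections the product equals $1$. The corrections do not change the images $z\xi_i$ in $\gr_j\fu$, so we have a nontrivial bending. This proves the claim.

It follows that $\bigoplus_i\fh_i\to\fu$ is injective. Thus $\sum_i\codim X_{w_i'}\le\dim G/P$, which forces $w_i'=w_i$ for all $i$. The conormal spaces $\fh_i$ then span $\fu$, so the tangent spaces intersect in zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_levi}]
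There are finitely many problems to consider, so we may fix one. Let $S$ be the intersection of the $X_{w_i}(F_i(t))$ over $\Z[t^{\pm1}]$, and define $\mathcal S$ as in Proposition \ref{criterion}. By Lemma \ref{rigidity} and Proposition \ref{transverse}, the intersection is transverse over every $\Lambda$-field $K$. In particular, $\mathcal S$ is contained in each cell $X_{w_i}^\circ(F_i(t))$ as a set. Since $\mathcal S$ is reduced, it is contained in each cell as a scheme. So a tangent vector to $\mathcal S_K$ is tangent to all $r$ cells, and must be zero. Proposition \ref{criterion} now gives the statements about reality and Laurent series. Finally, transversality over the algebraic closure of $\Q((t))$ implies transversality for all but finitely many complex values of $t$.
\end{proof}

\section{Lagrangian subspaces and quadratic forms}\label{sec_lagrangian}

\subsection{Background}
We assume $n\ge2$, since $\LG_1=\mathbb P^1$. Write $F^m$ for the $m$-dimensional member of a flag $F$. An isotropic flag is the same as a Lagrangian subspace $F^n$ together with a complete flag in it. The Schubert varieties of $\LG_n$ are indexed by strict partitions $\lambda=(\lambda_1>\cdots>\lambda_\ell>0)$ with $\lambda_1\le n$. The variety $X_\lambda(F)$ has codimension $|\lambda|$, and it consists of the Lagrangian subspaces $V$ such that
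\begin{equation}\label{conditions}
\dim(V\cap F^{n+1-\lambda_j})\ge j\qquad\text{for }1\le j\le\ell.
\end{equation}
Imposed on $\ell$-dimensional subspaces of $F^n$, the same conditions define a Schubert variety $\Omega_\lambda(F)$ in the Grassmannian $\Gr_{\ell,n}$. Its codimension is $|\lambda|-\binom{\ell+1}2$. Every $V\in X_\lambda(F)$ contains a member of $\Omega_\lambda(F)$.

We first treat three conditions. Fix strict partitions $\lambda^1,\lambda^2,\lambda^3$ with $\sum|\lambda^i|=\binom{n+1}2$, and let $\ell_1,\ell_2,\ell_3$ be their lengths. Put
\[
k:=\ell_1+\ell_2+\ell_3-n,\qquad \delta:=\binom{n+1}2-\sum_{i=1}^3\binom{\ell_i+1}2.
\]
Let $Q$ be a nondegenerate real symmetric bilinear form on $E:=\C^n$. Give $E\oplus E$ the symplectic form
\[
\omega\big((x,y),(x',y')\big):=Q(x,y')-Q(y,x').
\]
The subspaces $L_1:=E\oplus0$ and $L_2:=0\oplus E$, and the diagonal $L_3$, are Lagrangian. Each is a copy of $E$. Given complete flags $F_1,F_2,F_3$ in $E$, we obtain three isotropic flags by placing
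\begin{equation}\label{isotropic_flags}
F_1\text{ in }L_1,\qquad F_2^\perp\text{ in }L_2,\qquad F_3\text{ in }L_3,
\end{equation}
where $\perp$ refers to $Q$.

Let $\Omega_2$ be the set of all $C$ with $C^\perp\in\Omega_{\lambda^2}(F_2^\perp)$. This is a Schubert variety for $F_2$, and it does not depend on $Q$. Define
\[
\Omega:=\Omega_{\lambda^1}(F_1)\times\Omega_2\times\Omega_{\lambda^3}(F_3)\ \subseteq\ Y:=\Gr_{\ell_1,n}\times\Gr_{n-\ell_2,n}\times\Gr_{\ell_3,n}.
\]
Then $\Omega$ has codimension $\delta$ in $Y$. Also define
\[
\Sigma_Q:=\{(A_1,C,A_3)\in Y : A_1+A_3\subseteq C\text{ and }Q(A_1,A_3)=0\}.
\]

\begin{lem}\label{reduction}
Suppose that every point $(A_1,C,A_3)$ of $\Sigma_Q\cap\Omega$ is real and satisfies $C=A_1+A_3$. Then all solutions of the Schubert problem $(\lambda^1,\lambda^2,\lambda^3)$ with the flags \eqref{isotropic_flags} are real.
\end{lem}

\begin{proof}
Let $V$ be a solution. Choose $\ell_i$-dimensional subspaces of $V\cap L_i$ which satisfy \eqref{conditions}, and let $A_1,A_2,A_3$ be the corresponding subspaces of $E$. They are pairwise orthogonal because $V$ is isotropic. So $(A_1,A_2^\perp,A_3)\in\Sigma_Q\cap\Omega$. Hence the $A_i$ are real, and $\dim(A_1\cap A_3)=k$. The three chosen subspaces span a subspace of $V$ of dimension
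\[
\ell_1+\ell_2+\ell_3-\dim(A_1\cap A_2\cap A_3)\ \ge\ n.
\]
So they span $V$, and $V$ is real.
\end{proof}

\subsection{The limit problem}
For $s>0$, let
\[
Q_s(x,y):=\sum_{q=1}^n(-1)^qs^{2q}x_qy_q.
\]
For a subspace $A$, let $\rk_q(A)$ be the dimension of its projection to the first $q$ coordinates. The following closed subset of $Y$ is defined over $\Z$:
\[
\Sigma:=\{(A_1,C,A_3)\in Y : A_1+A_3\subseteq C\text{ and }\rk_q(A_1)+\rk_q(A_3)\le q\text{ for all }q\in[n]\}.
\]

\begin{lem}\label{limit}
Any limit of points of $\Sigma_{Q_s}$ as $s\to0$ lies in $\Sigma$.
\end{lem}

\begin{proof}
Take a convergent sequence of such points $(A_1,C,A_3)$. Multiply the $q$th coordinate by $s^q$ for every $q$, and let $I$ index a Pl\"ucker coordinate of largest modulus of the image of $A_1$. We may assume that $I$ is constant along the sequence. There are then numbers $b_{pi}$ of modulus at most $1$ such that $A_1$ is defined by
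\[
x_p=\sum_{i\in I}b_{pi}s^{i-p}x_i\qquad(p\notin I).
\]
By orthogonality, every $y\in A_3$ satisfies
\[
y_i=-\sum_{p\notin I}(-1)^{p-i}b_{pi}s^{p-i}y_p\qquad(i\in I).
\]
Consider the equations whose left-hand side is one of the first $q$ coordinates. In these, every coordinate beyond the $q$th has coefficient $O(s)$. So the projection of $A_1$ to the first $q$ coordinates is within $O(s)$ of a linear map of rank at most $|[q]\cap I|$. The same holds for $A_3$ with the bound $|[q]\setminus I|$. In the limit we get $\rk_q(A_1)+\rk_q(A_3)\le q$.
\end{proof}

We now stratify $\Sigma$, over any field. The \emph{pivots} of a subspace $A$ are the indices $q$ with $\rk_q(A)>\rk_{q-1}(A)$. Given $(A_1,C,A_3)\in\Sigma$, put $A_0:=A_1\cap A_3$, and let $I_0,I_1,I_3$ be the sets of pivots of $A_0,A_1,A_3$. Then $I_0\subseteq I_1\cap I_3$.

Take the reduced echelon basis of $A_0$. For $i=1,3$, take also the vectors in the reduced echelon basis of $A_i$ whose pivots are not in $I_0$. These vectors determine $A_0,A_1,A_3$. The number of their free entries is
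\begin{equation}\label{free_entries}
f:=\sum_{p\in I_0}\#\{q>p : q\notin I_0\}+\sum_{i\in\{1,3\}}\ \sum_{p\in I_i\setminus I_0}\#\{q>p : q\notin I_i\}.
\end{equation}

\begin{defn}
We call $(I_0,I_1,I_3)$ a \emph{tiling} if $[\ell_1+\ell_3]$ is the disjoint union of $I_1\setminus I_0$, $I_3\setminus I_0$, and the pairs $\{p-1,p\}$ for $p\in I_0$. A \emph{main cell} of $\Sigma$ is the set of points whose pivots form a given tiling with $|I_0|=k$.
\end{defn}

On a main cell we have $C=A_1+A_3$, and the free entries identify the cell with an affine space of dimension $f$.

\begin{lem}\label{dimension}
Let $(A_1,C,A_3)\in\Sigma$, and put $j:=\dim C-\dim(A_1+A_3)$. Then $f+j\ell_2\le\delta$, with equality if and only if the point lies in a main cell.
\end{lem}

\begin{proof}
Put $h:=|I_0|=k+j$, $a:=\ell_1-h$, and $b:=\ell_3-h$. There are $m:=h+a+b=n-\ell_2-j$ echelon vectors. Give weight $2$ to those of $A_0$, and weight $1$ to the others. List them in order of their pivots, breaking ties arbitrarily. Let $\iota$ be the number of pairs in which a vector of weight $1$ precedes one of weight $2$, and let $\pi$ be the sum of all $m$ pivots. Then
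\[
f=nm-\pi-\iota-\binom h2-\binom a2-\binom b2.
\]
By the rank inequalities defining $\Sigma$, the pivot of each vector is at least the total weight of the list up to and including that vector. Equality holds for all vectors precisely when the pivots form a tiling.

The sum of these partial weights, plus $\iota$, does not depend on the order of the list. Indeed, a pair of vectors of different weights contributes $2$ in either order. Computing it with the vectors of weight $2$ first, we obtain
\[
\pi+\iota\ \ge\ \binom{\ell_1+\ell_3+1}2-h^2=\binom{\ell_1+1}2+\binom{\ell_3+1}2+ha+hb+ab.
\]
Therefore
\[
f\ \le\ nm-\binom m2-\binom{\ell_1+1}2-\binom{\ell_3+1}2.
\]
Finally,
\[
nm-\binom m2=\binom{n+1}2-\binom{\ell_2+j+1}2=\binom{n+1}2-\binom{\ell_2+1}2-j\ell_2-\binom{j+1}2.
\]
So $f+j\ell_2\le\delta-\binom{j+1}2$, with equality precisely for tilings.
\end{proof}

Now apply Definition \ref{defn_flags} with $G=\SL_n$ and $r=4$. The last flag $F_4=w_0B$ is the one whose Schubert cells are the sets of subspaces with given pivots. We use the other three flags to define $\Omega$.

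\begin{prop}\label{limit_real}
Let $F_i=F_i(t)$ for $i=1,2,3$. For all sufficiently small $t>0$, the set $\Sigma\cap\Omega$ is finite and consists of real points. Each of them lies in a main cell of $\Sigma$ and in the open cell of $\Omega$, and these two cells meet transversely there.
\end{prop}

\begin{proof}
Work first over a $\Lambda$-field $K$, with $E=K^n$. The trace pairing identifies the cotangent space of a Grassmannian at $A$ with
\[
\fn_A:=\Hom(E/A,A)\subseteq\operatorname{End}(E).
\]
The product of any two elements of $\fn_A$ is zero. The conormal space at $A$ of its Schubert cell for a flag $F$ is $\fn_A\cap\fn(F)$, where $\fn(F)$ is the Lie algebra of $U(F)=1+\fn(F)$. The conormal space of the incidence variety $\{A\subseteq A'\}$ consists of the pairs $(\alpha,-\alpha)$ with $\alpha\in\fn_A\cap\fn_{A'}$.

Let $x=(A_1,C,A_3)\in\Sigma\cap\Omega$, and put $A_0:=A_1\cap A_3$. Consider the first-order deformations of $(A_0,A_1,C,A_3)$ which preserve the inclusions $A_0\subseteq A_i\subseteq C$ for $i=1,3$, and which keep $A_0,A_1,A_3$ in their Schubert cells for $F_4$. Let $T$ be their image in the tangent space of $Y$ at $x$. Such a deformation of $(A_0,A_1,A_3)$ is determined by the changes in the $f$ free entries. This determines the tangent vector $C\to E/C$ on $A_1+A_3$, leaving at most $j\ell_2$ further parameters. By Lemma \ref{dimension}, we have $\dim T\le\delta$, and the inequality is strict unless $x$ lies in a main cell.

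Let $\mathcal N$ be the conormal space at $x$ of the product of the Schubert cells for $F_1,F_2,F_3$ which contains $x$. Then $\dim\mathcal N\ge\delta$, and the inequality is strict unless $x$ lies in the open cell of $\Omega$.

We claim that the restriction map $\mathcal N\to T^*$ is injective. Let $(\gamma_1,\gamma_2,\gamma_3)$ be in its kernel, so that $\gamma_i\in\fn(F_i)$. Extend it by zero to a covector at $(A_0,A_1,C,A_3)$. This covector annihilates the deformations above, so it is a sum of conormal vectors of the conditions which define them. That is, there are
\[
\nu_i\in\fn_{A_i}\cap\fn(F_4)\ \ (i=0,1,3),\qquad \alpha_i\in\fn_{A_0}\cap\fn_{A_i},\quad \beta_i\in\fn_{A_i}\cap\fn_C\ \ (i=1,3)
\]
such that
\[
\gamma_1=\nu_1+\alpha_1+\beta_1,\qquad \gamma_2=-\beta_1-\beta_3,\qquad \gamma_3=\beta_3+\alpha_3+\nu_3,\qquad \nu_0=\alpha_1+\alpha_3.
\]
In each of these four sums, all terms lie in a single space $\fn_A$. Therefore
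\begin{align*}
&(1+z\gamma_1)(1+z\gamma_2)(1+z\gamma_3)\\
&\quad=(1+z\nu_1)(1+z\alpha_1)(1+z\beta_1)\cdot(1-z\beta_1)(1-z\beta_3)\cdot(1+z\beta_3)(1+z\alpha_3)(1+z\nu_3)\\
&\quad=(1+z\nu_1)(1+z\nu_0)(1+z\nu_3).
\end{align*}
The last expression lies in $U(F_4)$. So the three elements $1+z\gamma_i$, together with the inverse of their product, form a bending of $F_1,\dots,F_4$. By Lemma \ref{rigidity}, all $\gamma_i$ are zero. This proves the claim.

We conclude that $\dim\mathcal N=\dim T=\delta$. Hence $x$ lies in a main cell and in the open cell of $\Omega$, and no nonzero vector of $T$ is tangent to $\Omega$.

Now let $S:=\Sigma\cap\Omega$ over $\Z[t^{\pm1}]$, and define $\mathcal S$ as in Proposition \ref{criterion}. We have shown that $\mathcal S$ lies in the union of the main cells. Pivots can only increase under specialization, and the sum of the pivots of $A_1$ and $A_3$ equals $\binom{\ell_1+\ell_3+1}2+k$ on every main cell. Hence $I_1$, $I_3$, and $I_0=I_1\cap I_3$ are locally constant on $\mathcal S$. The map of vector bundles $A_1\oplus A_3\to C$ on $\mathcal S$ is surjective, so its kernel defines a subbundle $A_0$ of both $A_1$ and $A_3$. Since $\mathcal S$ is reduced, on each connected component the morphisms given by $A_0,A_1,A_3$ factor through the corresponding Schubert cells for $F_4$. For the same reason, $\mathcal S$ is a subscheme of the open cell of $\Omega$. So a tangent vector to $\mathcal S_K$ lies in $T$ and is tangent to $\Omega$, and must be zero.

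Proposition \ref{criterion} gives finiteness and reality. The remaining assertions hold over the algebraic closure of $\Q((t))$, since a main cell has dimension $\delta$ and its tangent space is contained in $T$. Hence they hold for all but finitely many complex values of $t$.
\end{proof}

\subsection{Separating the sheets}
We next describe $\Sigma_{Q_s}$ near a complex point $x$ of a main cell, with tiling $(I_0,I_1,I_3)$. This is the only place where the signs in $Q_s$ matter.

Let $(A_1,C,A_3)$ be near $x$, with $A_1+A_3\subseteq C$. Then $C=A_1+A_3$, and $A_0=A_1\cap A_3$ has dimension $k$. For $p\in I_0$, let $v_p\in A_0$ be the vector whose coordinates in the positions $I_0$ agree with those of the unit vector $e_p$. For $p\in I_i\setminus I_0$, define $v_p\in A_i$ in the same way, using the positions $I_i$. The remaining entries $v_p(q)$ are local coordinates on the variety $\{A_1+A_3\subseteq C\}$. Let $c$ be the list of those with $q>p$, and let $\eta$ be the list of those with $q<p$. The main cell is defined by $\eta=0$.

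\begin{lem}\label{sheets}
For $c$ in a bounded set and $s>0$ sufficiently small, the solutions of $Q_s(A_1,A_3)=0$ in these coordinates form $2^k$ graphs $\eta=\eta_\epsilon(c,s)$, indexed by $\epsilon\in\{\pm1\}^{I_0}$. Each $\eta_\epsilon$ is holomorphic in $(c,s)$ near $s=0$, is real when $c$ and $s$ are real, and vanishes at $s=0$.
\end{lem}

\begin{proof}
Put $\hat v_p(q):=s^{q-p}v_p(q)$. The equations become
\[
Q_1(\hat v_p,\hat v_{p'})=0\qquad\text{for }p\in I_1,\ p'\in I_3.
\]
The entries $\hat v_p(q)$ with $q>p$ are polynomials in $(c,s)$ which vanish at $s=0$. We solve for those with $q<p$, in increasing order of $p$. We show by induction that $\hat v_p$ is holomorphic in $(c,s)$, is real for real $(c,s)$, and at $s=0$ equals
\[
e_p\ \text{ if }p\notin I_0,\qquad e_p+\epsilon_pe_{p-1}\ \text{ if }p\in I_0.
\]
For $p'\in I_1\cup I_3$, let $q(p'):=p'-1$ if $p'\in I_0$, and let $q(p'):=p'$ otherwise.

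Suppose that $p\in I_1\setminus I_0$. There is one new equation for each $p'\in I_3$ with $p'<p$, and it is linear in $\hat v_p$. Because the pivots form a tiling, the unknown entries of $\hat v_p$ are exactly those in the positions $q(p')$. At $s=0$, the equation for $p'$ reads $\pm\hat v_p(q(p'))=0$. So for small $s$ the system has a unique solution, which has the required properties. The case $p\in I_3\setminus I_0$ is symmetric.

Suppose that $p\in I_0$. There is one new linear equation for each $p'\in I_1\cup I_3$ with $p'<p$, and there is the equation $Q_1(\hat v_p,\hat v_p)=0$. The unknowns are the entries in the positions $q(p')$, together with $\zeta:=\hat v_p(p-1)$. As before, the linear equations express the former as affine functions of $\zeta$, whose coefficients vanish at $s=0$. The last equation is then a quadratic in $\zeta$. Since the signs in $Q_1$ alternate, at $s=0$ it reads
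\[
(-1)^p(1-\zeta^2)=0.
\]
So for small $s$ it has exactly two roots, one near each $\epsilon_p=\pm1$. They are holomorphic in $(c,s)$, and real when $c$ and $s$ are real.

This completes the induction. Finally, the entries $v_p(q)=s^{p-q}\hat v_p(q)$ with $q<p$ vanish at $s=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_lagrangian}}
Call an $r$-tuple of real flags \emph{good} for $G/P$ if \eqref{schubert_problem} is transverse, with all points real, for every Schubert problem with $r$ conditions.

\begin{prop}\label{three}
There is a good triple of flags for $\LG_n$.
\end{prop}

\begin{proof}
Fix $t>0$ so small that Proposition \ref{limit_real} holds for all $(\lambda^1,\lambda^2,\lambda^3)$. Let $F_i'$ be real flags near $F_i(t)$, let $\Omega'$ be defined using them, and let $s>0$ be small.

By Lemma \ref{limit} and the compactness of $Y$, every point of $\Sigma_{Q_s}\cap\Omega'$ is close to one of the finitely many points $x\in\Sigma\cap\Omega$. In particular it satisfies $C=A_1+A_3$, and it lies on one of the graphs of Lemma \ref{sheets}. At $s=0$ each graph is the main cell, which meets $\Omega$ transversely at the real point $x$. By the implicit function theorem, each graph meets $\Omega'$ in exactly one point near $x$. The graph and $\Omega'$ are both invariant under complex conjugation, so this point is real.

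By Lemma \ref{reduction}, all solutions of all problems $(\lambda^1,\lambda^2,\lambda^3)$ are therefore real for the isotropic flags \eqref{isotropic_flags} built from $Q_s$ and $F_1',F_2',F_3'$. Fix $s$. The triples $(F_1',F_2',F_3')$ which we allow form a nonempty open set of real triples, so they are Zariski dense. The complex symplectic group acts transitively on triples of pairwise transverse Lagrangian subspaces. Hence by \cite{Kle74}, we can choose the $F_i'$ so that all of the intersections are also transverse.
\end{proof}

The passage from three conditions to any number is a version of Schubert induction; cf.\ \cite{Vak06b}.

\begin{lem}\label{induction}
If $G/P$ has a good triple of flags, then it has a good $r$-tuple for every $r\ge3$.
\end{lem}

\begin{proof}
Let $r\ge4$. By induction and translation, we may take a good triple $(F_1,F_2,w_0B)$ and a good $(r-1)$-tuple $(B,F_3,\dots,F_r)$. Fix a Schubert problem $(w_1,\dots,w_r)$, and put $Z:=X_{w_1}(F_1)\cap X_{w_2}(F_2)$. Write $[X_{w_1}][X_{w_2}]=\sum_v b_v[X_v]$, and let $n_v$ be the intersection number of $(v,w_3,\dots,w_r)$. The intersection number of our problem is $\sum_vb_vn_v$.

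For each $v$ in this sum, root subgroups give real coordinates $(x,y)$ on the open set $vB^-P/P$, in which $BvP/P=\{y=0\}$ and $B^-vP/P=\{x=0\}$. Let $h(\tau)$ be a regular dominant cocharacter. It scales the coordinates $x$ by positive powers of $\tau$, and the coordinates $y$ by negative powers.

Since the triple is good, $Z$ meets $\{x=0\}$ transversely in $b_v$ real points. Near them, $Z$ consists of $b_v$ disjoint graphs of holomorphic functions $y=\psi(x)$, each real for real $x$. As $\tau\to\infty$, the images of these graphs under $h(\tau)$ are eventually defined over any given compact set of values of $x$, and converge uniformly there to $y=0$. Since the $(r-1)$-tuple is good, $\{y=0\}$ meets $X_{w_3}(F_3)\cap\cdots\cap X_{w_r}(F_r)$ transversely in $n_v$ real points. For large real $\tau$, each of these gives a real transverse point of intersection on each of the $b_v$ graphs.

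So the flags $h(\tau)F_1,h(\tau)F_2,F_3,\dots,F_r$ give $\sum_vb_vn_v$ distinct real solutions at which the intersection is transverse. For large $\tau$ this holds for all Schubert problems at once. It persists when the real flags are perturbed. After a general perturbation every intersection is transverse \cite{Kle74}, and so there are no further solutions.
\end{proof}

Theorem \ref{thm_lagrangian} follows from Proposition \ref{three} and Lemma \ref{induction}.

\begin{proof}[Proof of Corollary \ref{cor_cominuscule}]
We may assume that the intersection number is nonzero and, by adding trivial conditions, that $r\ge3$. Since $U_P$ is abelian, it acts trivially on the tangent space at the base point. Moving a transverse solution to the base point then shows that the problem is Levi-movable. So Theorem \ref{thm_levi} applies when $G$ is simply laced.

The other cominuscule varieties are $\LG_n$, covered by Theorem \ref{thm_lagrangian}, and the quadrics of odd dimension. On a quadric, a Schubert problem has at most two solutions. The variety of tuples $(x,F_1,\dots,F_r)$ with $x\in\bigcap_iX^\circ_{w_i}(F_i)$ is smooth and irreducible and has a real point, so its real points are Zariski dense. It dominates $(G/B)^r$. Hence there are real flags for which the intersection is transverse and contains a real point. If there is a second point, it is real as well.
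\end{proof}

\subsection{Example: $\LG_3$}
Let $n:=3$, and take $\lambda^1=(2)$, $\lambda^2=(2,1)$, and $\lambda^3=(1)$. Then $k=1$ and $\delta=1$. A point of $\Sigma_{Q_s}$ has $A_1=C=A_3$, so $\Sigma_{Q_s}$ is the plane conic
\[
x_1^2-s^2x_2^2+s^4x_3^2=0.
\]
The variety $\Omega$ requires the point to lie on the projective line given by $F_1^2$. There is one tiling, with $I_0=I_1=I_3=\{2\}$. Its main cell is the affine line of points $(0:1:c)$, which meets a general real line in one real point. The two graphs of Lemma \ref{sheets} are
\[
\big({\pm}s\sqrt{1-s^2c^2}:1:c\big),
\]
and they give the two solutions of the problem, both real. If the signs in $Q_s$ were all equal, then the limit problem would be the same, but the conic would have no real points.

\end{document}
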